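\documentclass[12pt,reqno,oneside]{amsart}

\usepackage[totalwidth=16.5cm,totalheight=22cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}
\newtheorem{example}[Definition]{Example}

\def\O{\mathrm{O}}
\def\SO{\mathrm{SO}}
\def\U{\mathrm{U}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Fix{\mathrm{Fix}}
\def\ind{\mathrm{ind}}

\begin{document}

\title[Geodesic fibrations and the Berger conjecture]{On the geodesic fibration of spherical 3-orbifolds and the Berger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When all geodesics of a closed Riemannian orbifold are closed, they form a Seifert fibration of the unit tangent bundle. Berger conjectured that for a simply connected manifold this fibration has no exceptional fibers, that is, all prime geodesics have the same length. This was proved for $S^2$ by Gromoll and Grove, and for $S^n$ with $n\geq 4$ by Radeschi and Wilking. We prove it for $S^3$, which settles the conjecture for all spheres and in all odd dimensions. We then classify the geodesic fibrations of closed orientable three-orbifolds: up to scale, the geodesic flow is always smoothly conjugate to that of the spherical metric on the same orbifold.
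\end{abstract}

\maketitle

\section{Introduction}

A basic question on a space with a \emph{Seifert fibration} is whether the space determines the fibration. In dimension three the answer is most delicate for \emph{spherical orbifolds} $S^3/G$, where $G$ is a finite subgroup of $\SO(4)$. Mecchia and Seppi \cite{MS} showed that such an orbifold, if it is fibered, has one, two, three or infinitely many inequivalent fibrations. The other geometries are treated in \cite{MMS}.

Riemannian geometry attaches a further Seifert fibration to every spherical orbifold. A closed Riemannian manifold or orbifold $\mathcal O$ is called \emph{Besse} if all its geodesics are closed, and \emph{Zoll} if moreover all prime geodesics have the same length. On a Besse orbifold the geodesic flow is a circle action on the unit tangent bundle $T^1\mathcal O$. We call the decomposition into orbits the \emph{geodesic fibration}. For a manifold, its exceptional fibers are the geodesics which are shorter than the generic one. Besse metrics need not have constant curvature: on every sphere they come in infinite-dimensional families \cite[Chapter 4]{Bes}. It is therefore natural to ask whether the geodesic fibration depends on the metric. The central case of this question is a conjecture of Berger: \emph{every simply connected Besse manifold is Zoll}.

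Gromoll and Grove \cite{GG} proved the conjecture for $S^2$. Lange \cite{Lan} extended their result by showing that the lengths of the geodesics of a Besse $2$-orbifold are determined, up to scale, by its topology. In that case $T^1\mathcal O$ is itself a spherical $3$-orbifold, and one can use the classification of the Seifert fibrations of lens spaces \cite{GL}. Radeschi and Wilking \cite{RW} proved the conjecture for manifolds homeomorphic to $S^n$ with $n\geq 4$, by equivariant Morse theory on the free loop space. Their theorem does not cover $n=3$, and to our knowledge this case has remained open. Our main result settles it.

\begin{Theorem}\label{main}
If all geodesics of a closed simply connected Riemannian $3$-manifold are closed, then all its prime geodesics have the same length.
\end{Theorem}

A simply connected Besse orbifold of odd dimension is a manifold, by work of Amann, Lange and Radeschi \cite{ALR}, and it is then homeomorphic to a sphere. Together with \cite{GG} and \cite{RW}, Theorem \ref{main} thus gives:

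\begin{Corollary}
The Berger conjecture holds for spheres of every dimension, and for all manifolds and orbifolds of odd dimension.
\end{Corollary}

We do not address the remaining cases of the conjecture, which concern manifolds with the cohomology of a complex, quaternionic or octonionic projective space.

When $\mathcal O$ is not simply connected, exceptional fibers do occur. Our second result says that in dimension three they are always those of the spherical metric.

\begin{Theorem}\label{main orbifolds}
Let $\mathcal O$ be an orientable Besse $3$-orbifold. Then $\mathcal O$ is diffeomorphic to a spherical orbifold $S^3/G$ and, after rescaling the metric, there is a diffeomorphism
$$T^1\mathcal O\longrightarrow T^1(S^3/G)$$
which preserves the Liouville forms, commutes with $v\mapsto -v$, and conjugates the geodesic flows. Two orientable Besse $3$-orbifolds have equivalent geodesic fibrations if and only if they are diffeomorphic.
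\end{Theorem}

That $\mathcal O$ is diffeomorphic to a spherical orbifold already follows from \cite{ALR} and geometrization. The new part is the statement on the flow. It shows that the geodesic fibrations in dimension three are classified by the list of finite subgroups of $\SO(4)$ in \cite[Table 1]{MS}, up to conjugacy in $\O(4)$. The lengths of the geodesics and the volume can be read off from the group, see Corollary \ref{lengths}.

Let us describe the proof of Theorem \ref{main}. From \cite{RW} we take the general setting: the energy is a perfect Morse--Bott function for rational $S^1$-equivariant cohomology, and reversing the geodesics produces free actions of $\Z_2\times\Z_2$. We reprove what we need of this, since in dimension three the arguments are short. There are then three further steps. First, reversal acts by a \emph{scalar} in each degree of the equivariant cohomology of the loop space of $S^3$, relative to the constant loops. This excludes isolated exceptional fibers, so the base of the fibration is an almost complex $4$-manifold. Second, the characteristic numbers of this $4$-manifold leave only one possibility: the exceptional fibers fill a single copy of $\R P^3$, which is null-homologous in $T^1S^3$. Third, a cup product in the loop space shows that this $\R P^3$ must project to $S^3$ with non-zero degree, which is a contradiction.

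\subsection*{Organization of the paper}
Section \ref{sec prelim} contains the definitions, the spherical model, and two examples which a proof has to rule out. In Section \ref{sec loops} we study the loop space. In Section \ref{sec exceptional} we analyze the exceptional fibers and prove Theorem \ref{main}. Theorem \ref{main orbifolds} is proved in Section \ref{sec classification}.

\section{Spherical and Besse three-orbifolds}\label{sec prelim}

\subsection{The geodesic fibration}
We refer to \cite[Section 2]{MS} for the basic notions on orbifolds.

\begin{Definition}
A closed connected Riemannian orbifold $\mathcal O$ is \emph{Besse} if every orbit of the geodesic flow $\varphi_t$ on $T^1\mathcal O$ is periodic. The orbits are the fibers of its \emph{geodesic fibration}. Two geodesic fibrations are \emph{equivalent} if there is an orbifold diffeomorphism of the total spaces which maps fibers to fibers.
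\end{Definition}

By Wadsley's theorem \cite{Wad}, the geodesics of a Besse manifold have a common period. The next two results reduce our study to actions of finite groups on $S^3$.

\begin{Theorem}[{\cite{ALR}, with the Bott--Samelson theorem \cite[Chapter 7]{Bes}}]\label{thm ALR}
A Besse orbifold of odd dimension $n\geq 3$ is the quotient of a Besse manifold homeomorphic to $S^n$ by a finite group of isometries.
\end{Theorem}

\begin{Theorem}[{Perelman; \cite{BLP,DL}}]\label{thm geometrization}
Every smooth action of a finite group on a closed simply connected $3$-manifold is smoothly conjugate to an orthogonal action on $S^3$.
\end{Theorem}

From now on $M$ is a simply connected Besse $3$-manifold, so $M\cong S^3$, and $Y=T^1M\cong S^3\times S^2$. We rescale the metric so that the least common period is $1$. Then $\varphi$ is an effective action of $S^1=\R/\Z$ on $Y$ with finite stabilizers. A fiber is \emph{exceptional} if its stabilizer is non-trivial. We write $\pi\colon Y\to B=Y/S^1$ for the quotient map.

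Let $\alpha$ be the Liouville contact form on $Y$, whose Reeb flow is $\varphi$, and let $\xi=\ker\alpha$. The \emph{reversal} $\rho(v)=-v$ satisfies
$$\rho^*\alpha=-\alpha,\qquad \rho\varphi_t=\varphi_{-t}\rho,$$
so it extends the circle action to an action of $\O(2)$.

\begin{Lemma}\label{reversal free}
No fiber is mapped to itself by $\rho$.
\end{Lemma}
\begin{proof}
If $\rho(v)=\varphi_t(v)$, then $\rho$ fixes the unit vector $\varphi_{t/2}(v)$, which is absurd.
\end{proof}

We shall use two facts from Smith theory \cite[Chapter III]{Bre}. For an action of $\Z_p$ on a closed manifold, with $p$ prime, the total $\F_p$-Betti number of the fixed set is at most that of the manifold. Moreover, $\Z_2\times\Z_2$ cannot act freely on a closed manifold with the mod $2$ homology of a sphere.

\subsection{The spherical case}\label{subsec spherical}
Regard $S^3$ as the group of unit quaternions. As in \cite[Section 3]{MS}, let $\Phi\colon S^3\times S^3\to\SO(4)$ be the double cover given by $\Phi_{p,q}(x)=pxq^{-1}$. A point of $Y_0=T^1S^3$ is an orthonormal pair $(x,v)$. Let $S^2$ be the sphere of unit imaginary quaternions. The geodesic fibration of the round metric is
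\begin{equation}\label{round fibration}
Y_0\longrightarrow S^2\times S^2,\qquad (x,v)\longmapsto (a,b)=(vx^{-1},x^{-1}v),
\end{equation}
the geodesic being $t\mapsto e^{ta}x=xe^{tb}$. On the base, $\Phi_{p,q}$ acts by $(a,b)\mapsto(pap^{-1},qbq^{-1})$, so $\SO(4)$ induces all of $\SO(3)\times\SO(3)$. The reversal acts by $(a,b)\mapsto(-a,-b)$. The flow at half the period coincides with the action of $-\mathrm{Id}\in\SO(4)$.

\subsection{Two examples of non-uniqueness}\label{subsec examples}
The manifold $S^3\times S^2$ has many other Seifert fibrations. The following ones are not used in the proofs, but they explain their shape.

The Katok metrics with rational parameters \cite{Zil} are non-reversible Finsler metrics on $S^3$ whose geodesics are all closed, with different lengths. Hence any proof of Theorem \ref{main} has to use $\rho$.

For $m\geq 2$, the link of the singularity $z_1^2+z_2^2+z_3^2+z_4^{2m}=0$ is diffeomorphic to $S^3\times S^2$. The circle action with weights $(m,m,m,1)$ is a Reeb flow on it, and its exceptional fibers fill the submanifold $\{z_4=0\}\cong\R P^3$. Complex conjugation reverses the flow and preserves no fiber, as in Lemma \ref{reversal free}. These contact manifolds are not distinguished from $T^1S^3$ by their contact homology, see \cite{Ueb}. They realize exactly the case which survives until Subsection \ref{subsec end}.

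\section{Closed geodesics and the loop space}\label{sec loops}

Let $\Lambda$ be the Hilbert manifold of $H^1$ loops $\R/\Z\to M$, and let $E(\gamma)=\int|\dot\gamma|^2$. We put $\Lambda^t=\{E\leq t^2\}$, so that $\Lambda^0\cong M$ consists of the constant loops. The group $\O(2)$ acts on $\Lambda$ by reparametrization and preserves $E$. We also write $\rho$ for the map $\gamma(s)\mapsto\gamma(-s)$. Cohomology has rational coefficients unless otherwise stated.

For $t>0$, the map $\gamma\mapsto\dot\gamma(0)/t$ identifies the critical points of length $t$ with $\Fix(\varphi_t)\subset Y$, compatibly with $\rho$. This set is empty unless $t$ is rational, in which case $\varphi_t$ has finite order. So $\Fix(\varphi_t)$ is a union of closed submanifolds with tangent spaces $\ker(d\varphi_t-\mathrm{Id})$. These are the spaces of periodic Jacobi fields, hence $E$ is a Morse--Bott function. By a \emph{critical manifold of length $t$} we mean a connected component of $\Fix(\varphi_t)$.

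\subsection{The index}
The polar decomposition of $d\alpha$ with respect to an $\O(2)$-invariant metric gives a complex structure $J$ on $\xi$ such that $d\alpha(\cdot,J\cdot)$ is a Hermitian metric. The maps $d\varphi_t$ are unitary on $\xi$, and $d\rho$ is antilinear. In particular, critical manifolds have dimension $1$, $3$ or $5$.

The tangent planes to the fibers of $Y\to M$ form an oriented Lagrangian subbundle $V\subset\xi$. We use the index theorem for closed geodesics in oriented manifolds in the following form \cite{Dui,LL,Lon}. Write the linearized flow on $\xi$ along a closed geodesic in a periodic symplectic frame whose first half spans $V$. Then the Morse index is the lower semicontinuous Conley--Zehnder index of the resulting path. This index is invariant under homotopies with fixed endpoints and additive under direct sums, and it equals $2\lceil a\rceil-1$ on the path $s\mapsto e^{2\pi i as}$, $s\in[0,1]$.

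\begin{Lemma}\label{index}
There is an integer $I\geq 1$ with the following properties.
\begin{enumerate}
\item The line bundle $\det_\C\xi$ has a unit section $\sigma$ with $d\varphi_t(\sigma(v))=e^{2\pi iIt}\sigma(\varphi_tv)$.
\item Suppose that $\varphi_t(v)=v$ with $t>0$. Let $e^{2\pi ia_1}$ and $e^{2\pi ia_2}$ be the eigenvalues of $d\varphi_t$ on $\xi_v$, with $a_1,a_2\in(0,1]$. Then $It-a_1-a_2$ is an integer, and the corresponding closed geodesic of length $t$ has index
\begin{equation}\label{index formula}
2(It-a_1-a_2)+2.
\end{equation}
\end{enumerate}
In particular all indices are even.
\end{Lemma}

The last assertion is a special case of Wilking's parity theorem \cite{Wil}.

\begin{proof}
An oriented orthonormal basis $(f_1,f_2)$ of $V_v$ is a unitary basis of $\xi_v$, and $\sigma_0(v)=f_1\wedge f_2$ does not depend on its choice. Define a smooth function $\theta$ by $\theta(v,0)=0$ and
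$$d\varphi_t(\sigma_0(v))=e^{2\pi i\theta(v,t)}\sigma_0(\varphi_tv).$$
Then $\theta(v,t+s)=\theta(v,t)+\theta(\varphi_tv,s)$, and $I=\theta(v,1)$ is an integer independent of $v$. Put $\beta(v)=\int_0^1(\theta(v,s)-Is)\,ds$. The integrand is $1$-periodic, so
$$\theta(v,t)=It+\beta(v)-\beta(\varphi_tv).$$
Hence $\sigma=e^{-2\pi i\beta}\sigma_0$ satisfies (1).

For (2), choose a periodic oriented orthonormal frame of $V$ along the orbit. In this frame the linearized flow is a path in $\U(2)$ whose determinant makes $\theta(v,t)=It$ turns. After a constant change of basis, it is homotopic with fixed endpoints to $s\mapsto\mathrm{diag}(e^{2\pi i(a_1+k)s},e^{2\pi ia_2s})$, where $k=It-a_1-a_2\in\Z$. Its index is $2k+2$. For $t=1$ the index is $2I-2$, whence $I\geq 1$.
\end{proof}

\subsection{The critical manifolds}

\begin{Lemma}\label{critical}
Let $C$ be a critical manifold. Then $C/S^1$ is a point, a topological $2$-sphere, or $B$. The space $B$ is simply connected, with Betti numbers $1,0,2,0,1$. The negative bundle of $E$ over $C$ is orientable.
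\end{Lemma}

\begin{proof}
If $\dim C=1$, then $C$ is one fiber. If $\dim C=5$, then $C=Y$. The space $B$ is simply connected because $Y$ is simply connected and the fibers are connected. Its Betti numbers follow from the rational Gysin sequence and Poincar\'e duality.

Suppose that $\dim C=3$. Then $C$ is fixed by a subgroup of $S^1$ of some prime order $p$. The fixed set of this subgroup has dimension at most $3$, so $C$ is one of its components. The total $\F_p$-Betti number of $C$ is thus at most $4$. Since $\alpha$ restricts to a contact form, $C$ is orientable, and we get $b_1(C)\leq 1$. The quotient $C/S^1$ is a closed surface, oriented by $d\alpha$, and $H^1(C/S^1)$ injects into $H^1(C)$. Hence it is a sphere.

Now let $\gamma\in C$ be the $j$-th iterate of a prime geodesic $c$. The stabilizer of $\gamma$ under rotation of loops is $\Z_j$. Its generator acts orthogonally on the negative space of $\gamma$, and the fixed subspace has dimension $\ind(c)$. This subspace has even codimension, so $\Z_j$ preserves orientation. The orientation cover of the negative bundle therefore descends to a double cover of $C/S^1$, which is simply connected.
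\end{proof}

We now apply equivariant Morse theory \cite{Hin}. For a critical length $t$ and small $\varepsilon>0$, Lemma \ref{critical} and the Thom isomorphism give
\begin{equation}\label{graded}
H^k_{S^1}(\Lambda^{t+\varepsilon},\Lambda^{t-\varepsilon})\cong\bigoplus_C H^{k-\ind(C)}(C/S^1),
\end{equation}
where $C$ runs over the critical manifolds of length $t$. These groups vanish for odd $k$. By \eqref{index formula}, only finitely many lengths contribute to each degree. All connecting homomorphisms are thus zero. Consequently the groups
$$\mathcal H^k=H^k_{S^1}(\Lambda,\Lambda^0)$$
vanish for odd $k$, and in general they have a finite filtration with successive quotients \eqref{graded}. This is the perfectness theorem of \cite{RW} in our situation.

\subsection{The action of the reversal}
Form the Borel construction using $E\O(2)$. Then $\rho$ induces an involution $\rho^*$ of $\mathcal H^*$ which preserves the filtration. It sends the generator $u\in H^2(BS^1)$ to $-u$.

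Since $M$ is diffeomorphic to a Lie group, $\Lambda\simeq M\times\Omega M$. So $H^*(\Lambda)=\Q[x,y]/(x^2)$. Here $x$ has degree $3$ and is pulled back from $M$ by $\gamma\mapsto\gamma(0)$, and $y$ generates $H^2(\Lambda)\cong H^2(\Omega M)$. Reversal of based loops acts by $-1$ on $\pi_2(\Omega M)$, hence $\rho^*y=-y$. As $\Lambda^0$ is a retract of $\Lambda$,
\begin{equation}\label{ordinary}
H^*(\Lambda,\Lambda^0)\ \text{ has the basis }\ \{y^j,\ xy^j\ :\ j\geq 1\}.
\end{equation}

\begin{Proposition}\label{scalar}
The dimension of $\mathcal H^{2j}$ is $0$ for $j=0$, $1$ for $j=1$, and $2$ for $j\geq 2$. The involution $\rho^*$ acts on $\mathcal H^{2j}$ as multiplication by $(-1)^j$.
\end{Proposition}

\begin{proof}
As $\mathcal H^*$ vanishes in odd degrees, the Gysin sequence breaks into exact sequences
$$0\to H^{2j-1}(\Lambda,\Lambda^0)\to\mathcal H^{2j-2}\xrightarrow{\ u\ }\mathcal H^{2j}\to H^{2j}(\Lambda,\Lambda^0)\to 0.$$
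The dimensions follow from \eqref{ordinary}. Assume inductively that $\rho^*=(-1)^{j-1}$ on $\mathcal H^{2j-2}$. Then $\rho^*=(-1)^j$ on $u\mathcal H^{2j-2}$. The same holds on the quotient $\mathcal H^{2j}/u\mathcal H^{2j-2}\cong\Q y^j$. An involution is diagonalizable, so $\rho^*=(-1)^j$ on $\mathcal H^{2j}$.
\end{proof}

\begin{Corollary}\label{invariant}
Every critical manifold is invariant under $\rho$. No critical manifold has dimension one.
\end{Corollary}

\begin{proof}
Suppose that $\rho(C)\neq C$. In degree $k=\ind(C)$, the map $\rho^*$ exchanges the two one-dimensional summands of \eqref{graded} given by $C$ and $\rho(C)$. It thus has both eigenvalues $1$ and $-1$ on a subquotient of $\mathcal H^k$, contrary to Proposition \ref{scalar}. The second assertion follows from Lemma \ref{reversal free}.
\end{proof}

\section{Exceptional fibers}\label{sec exceptional}

\subsection{The Seifert invariants}
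The basic form $d\alpha$ defines a class $\omega\in H^2(B;\R)\cong H^2_{S^1}(Y;\R)$. Note that $\pi^*\omega=0$ in $H^2(Y;\R)$.

\begin{Proposition}\label{invariants}
The exceptional fibers fill finitely many disjoint closed connected $3$-manifolds $N_1,\dots,N_r$, where $r\geq 0$. Moreover:
\begin{enumerate}
\item All points of $N_i$ have the same stabilizer, of order $m_i\geq 2$, and it acts faithfully by rotations on the normal planes.
\item $D_i=\pi(N_i)$ is a $2$-sphere. When it is oriented by $d\alpha$, we have $\langle\omega,[D_i]\rangle=e_i/m_i$ for a positive even integer $e_i$, and $H_1(N_i;\Z)\cong\Z_{e_i}$.
\item $I=2+\sum_{i=1}^r(m_i-1)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $v$ have a stabilizer of order $m\geq 2$. By Corollary \ref{invariant}, one eigenvalue of $d\varphi_{1/m}$ on $\xi_v$ equals $1$. The action is effective, so the other one is a primitive $m$-th root of unity. The slice theorem now gives the first assertion and (1).

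Each $N_i$ is a component of $\Fix(\varphi_{1/m_i})$. Hence it is $\rho$-invariant, and $D_i$ is a sphere by Lemma \ref{critical}. The action $s\mapsto\varphi_{s/m_i}$ makes $N_i\to D_i$ a principal $\R/\Z$-bundle with connection form $m_i\alpha$. Its curvature $m_i\,d\alpha$ is an area form. So $e_i=m_i\langle\omega,[D_i]\rangle$ is a positive integer, and $H_1(N_i;\Z)\cong\Z_{e_i}$. On $N_i$ the maps $\rho$ and $\varphi_{1/(2m_i)}$ are commuting involutions. By Lemma \ref{reversal free} they generate a free action of $\Z_2\times\Z_2$. Thus $N_i$ is not a mod $2$ homology sphere, and $e_i$ is even.

For (3) we compute $\sum_{k\leq K}\dim\mathcal H^k$ in two ways. By Proposition \ref{scalar} it equals $K+O(1)$. On the other hand, in each interval of lengths $(l,l+1]$, with $l$ a non-negative integer, $Y$ occurs once as a critical manifold and $N_i$ occurs $m_i-1$ times. By \eqref{graded} they contribute $4+2\sum(m_i-1)$ classes, whose degrees are $2Il+O(1)$ by \eqref{index formula}. Letting $K\to\infty$ gives $4+2\sum(m_i-1)=2I$.
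\end{proof}

\subsection{The base of the fibration}
Formula \eqref{chern} below is the usual ramification formula for the base of a Seifert bundle; compare Koll\'ar \cite{Kol}. We include the argument because the signs matter.

\begin{Proposition}\label{base}
The space $B$ has the structure of a closed almost complex $4$-manifold in which the $D_i$ are embedded almost complex spheres. Let $\delta_i$ be the Poincar\'e dual of $D_i$. Then:
\begin{enumerate}
\item $\omega\cdot\omega>0$, and $\pi^*\delta_i$ is $m_i$ times the Poincar\'e dual of $N_i$.
\item In $H^2(B;\R)$ we have
\begin{equation}\label{chern}
c_1(B)=I\omega+\sum_{i=1}^r\Big(1-\frac1{m_i}\Big)\delta_i.
\end{equation}
\item $\rho$ induces a free involution $\tau$ of $B$ acting by $-1$ on $H^2(B)$, and the signature of $B$ is zero.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\nu_i\subset\xi|_{N_i}$ be the normal bundle of $N_i$, which is a Hermitian line bundle. Identify a neighborhood of its zero section $\O(2)$-equivariantly with a neighborhood of $N_i$. The stabilizer acts trivially on $\nu_i^{\otimes m_i}$, so this bundle descends to a line bundle $L_i$ on $D_i$. The map $z\mapsto z^{\otimes m_i}$ identifies $\nu_i/S^1$ with the total space of $L_i$. These charts make $B$ a smooth manifold, for which $\pi$ and $\tau$ are smooth.

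A unitary connection on $L_i$ and the complex structure of $D_i$ define an almost complex structure on the total space of $L_i$. The connection induces one on $\nu_i$, for which the flow is parallel transport. This defines an invariant complex structure $J_i$, near $N_i$, on the quotient of $TY$ by the flow direction, which we identify with $\xi$. By construction $d\pi$ is complex linear for $J_i$. Since $J_i=J$ along $N_i$, we can deform $J$ through invariant complex structures until it equals $J_i$ near each $N_i$. The resulting structure descends to $B$, and the $D_i$ are almost complex. It induces the same orientation as $d\alpha\wedge d\alpha$, so $\omega\cdot\omega>0$.

The line bundle with first Chern class $\delta_i$ has a section vanishing transversally along $D_i$. Its pull-back to $Y$ vanishes along $N_i$ like $z^{m_i}$. So the equivariant Poincar\'e dual of $N_i$ is $\delta_i/m_i$, which completes (1). The determinant of $d\pi\colon\xi\to\pi^*TB$ is an invariant section of $(\det_\C\xi)^{-1}\otimes\pi^*\det_\C TB$. It vanishes only along the $N_i$, like $z^{m_i-1}$. Hence
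$$c_1(B)=c_1^{S^1}(\xi)+\sum_i(m_i-1)\frac{\delta_i}{m_i}.$$
To compute the first term we may use the original $J$ and the section $\sigma$ of Lemma \ref{index}. The formula $\nabla\sigma=-2\pi iI\,\alpha\otimes\sigma$ defines an invariant connection on $\det_\C\xi$ for which the flow is parallel transport. Its Chern form is $I\,d\alpha$, and (2) follows.

The involution $\tau$ is free by Lemma \ref{reversal free}. It preserves orientation, because $\rho$ preserves $d\alpha\wedge d\alpha$. Its Lefschetz number $2+\mathrm{tr}(\tau^*|H^2(B))$ vanishes and $b_2(B)=2$, so $\tau^*=-1$ on $H^2(B)$. The closed oriented manifold $B/\tau$ therefore has $b_2=0$. The signature is multiplicative under finite coverings, and (3) follows.
\end{proof}

\begin{Proposition}\label{one component}
Suppose that there are exceptional fibers. Then $r=1$, $e_1=2$ and $[N_1]=0$ in $H_3(Y;\Q)$.
\end{Proposition}

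\begin{proof}
The adjunction formula gives $c_1(B)\cdot\delta_i=2+\delta_i^2$. Comparing it with \eqref{chern}, we find
\begin{equation}\label{selfintersection}
\delta_i^2=Ie_i-2m_i.
\end{equation}
By Proposition \ref{invariants} we have $e_i\geq 2$ and $I>m_i$, so $\delta_i^2>0$. The classes $\delta_i$ are pairwise orthogonal, while the intersection form has rank $2$ and signature $0$. Hence $r=1$.

We drop the subscripts and put $h=m\omega$. Then $I=m+1$, and
$$h\cdot\delta=e,\qquad \delta^2=(m+1)e-2m,\qquad m\,c_1(B)=(m+1)h+(m-1)\delta.$$
A closed almost complex $4$-manifold satisfies $c_1^2=2\chi+3\,\mathrm{sign}$, so $c_1(B)^2=8$. Therefore
\begin{align*}
8m^2&=(m+1)^2h^2+2(m^2-1)e+(m-1)^2\big((m+1)e-2m\big)\\
&=(m+1)^2\big(h^2+(m-1)e\big)-2m(m-1)^2,
\end{align*}
that is,
$$h^2=2m-(m-1)e.$$
If $e\geq 4$, this gives $h^2\leq 4-2m\leq 0$, which is impossible. As $e$ is even, we obtain $e=2$ and
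$$h^2=h\cdot\delta=\delta^2=2.$$
So $\delta-h$ is orthogonal to $h$ and has square zero. The orthogonal complement of $h$ is negative definite, hence $\delta=h$. It follows that $\pi^*\delta=m\,\pi^*\omega=0$, and we conclude by Proposition \ref{base}(1).
\end{proof}

\subsection{Proof of the Berger conjecture in dimension three}\label{subsec end}
It remains to exclude the configuration of the second example in Subsection \ref{subsec examples}. For this we use the ring structure of the ordinary cohomology of $\Lambda$.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there are exceptional fibers. By Proposition \ref{one component} they fill one manifold $N$, with stabilizer of order $m\geq 2$, and $I=m+1$. The critical lengths are the numbers $j/m$ with $j\geq 1$. At the length $j/m$ there is exactly one critical manifold, which is $Y$ if $m$ divides $j$ and $N$ otherwise. In both cases we may take $a_1=1$ in \eqref{index formula}, so its index is
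$$2\Big\lceil\frac{(m+1)j}{m}\Big\rceil-2.$$
This is $2$ for $j=1$, $4$ for $j=2$, and at least $6$ for $j\geq 3$.

Fix $t\in(1/m,2/m)$. Since $H^1(N)=H^1(Y)=0$ and the negative bundles are orientable, no critical manifold with $j\geq 2$ contributes to ordinary cohomology in degree $5$. Thus $H^5(\Lambda,\Lambda^t)=0$, and the restriction
$$H^5(\Lambda,\Lambda^0)\longrightarrow H^5(\Lambda^t,\Lambda^0)$$
is injective. By \eqref{ordinary}, the class $x\cup y$ has non-zero image.

Let $W\subset\Lambda^t$ be a small negative disc bundle over the critical manifold $N$ of length $1/m$. By Morse theory, restriction identifies $H^*(\Lambda^t,\Lambda^0)\cong H^*(\Lambda^t,\Lambda^{1/m-\varepsilon})$ with $H^*(W,\partial W)$, as modules over $H^*(\Lambda)$. Hence $x$ has non-zero restriction to $W$, and so to $N$. On $N$ the map $\gamma\mapsto\gamma(0)$ is the composition $N\subset Y\to M$, which therefore has non-zero degree. This contradicts $[N]=0$ in $H_3(Y;\Q)$.
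\end{proof}

\section{Classification by diffeomorphism type}\label{sec classification}

\subsection{General strategy}
Let $\mathcal O$ be an orientable Besse $3$-orbifold. By Theorem \ref{thm ALR} we have $\mathcal O=M/\Gamma$, where $M$ is as above and $\Gamma$ is a finite group of orientation-preserving isometries. Then $T^1\mathcal O=Y/\Gamma$. Theorem \ref{thm geometrization} provides a representation $\Gamma\to\SO(4)$ which models the action on $M$. We first construct a second representation, which models the action on the geodesic flow. We then show that the two are conjugate.

\subsection{Linearizing the flow}
We need the following result on symplectic $4$-manifolds.

\begin{Theorem}\label{thm symplectic}
Let $(X,\eta)$ be a closed symplectic $4$-manifold such that $[\eta]$ is integral and $c_1(X)=2[\eta]$. Then $X$ is symplectomorphic to a product of two spheres of area $1$. For every compatible almost complex structure, the pseudoholomorphic spheres in the classes of the two factors are the fibers of the two projections of a smooth splitting $X\cong\Sigma_1\times\Sigma_2$, with $\Sigma_i\cong S^2$.
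\end{Theorem}

Indeed, by Ohta and Ono \cite{OO} such an $X$ is diffeomorphic to a del Pezzo surface, which must be $S^2\times S^2$ since $c_1$ is even. The form is standard by Lalonde and McDuff \cite{LM}. The last assertion is due to Gromov \cite[2.4.A]{Gro}. The first step of the next proof is an equivariant form of his argument for the symplectomorphism group of $S^2\times S^2$.

In this subsection we rescale the round metric so that its geodesics have length $1$. We denote the Liouville form and the reversal of $Y_0$ by $\alpha_0$ and $\rho_0$.

\begin{Proposition}\label{linearization}
There are an injective homomorphism $\iota\colon\Gamma\to\SO(4)$ and an $\iota$-equivariant diffeomorphism $F\colon Y\to Y_0$ such that $F^*\alpha_0=\alpha$ and $F\rho=\rho_0F$.
\end{Proposition}

\begin{proof}
By Theorem \ref{main}, $\pi\colon Y\to B$ is a principal circle bundle with connection $\alpha$. Its curvature $\eta$ is a symplectic form with integral class $\omega$. Propositions \ref{invariants} and \ref{base}, with $r=0$, give $c_1(B)=2\omega$. So Theorem \ref{thm symplectic} applies.

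\smallskip
\emph{Step 1: the base.} The group $\Gamma\times\langle\tau\rangle$ acts on $B$. The elements of $\Gamma$ preserve $\eta$, and $\tau^*\eta=-\eta$. From an invariant metric we obtain a compatible almost complex structure which is preserved by $\Gamma$ and reversed by $\tau$. The group $\Gamma$ fixes $\omega$. It also acts trivially on $H^2(B)/\Q\omega\cong H^2(Y)$, because it preserves the orientation of $M$. Being finite, it acts trivially on $H^2(B)$, where $\tau$ acts by $-1$.

Each of the two families of pseudoholomorphic spheres is therefore invariant, and $\Gamma\times\langle\tau\rangle$ acts diagonally on $B=\Sigma_1\times\Sigma_2$. Orient the factors so that $\eta$ is positive on them. Then $\Gamma$ preserves both orientations and $\tau$ reverses both. Finite group actions on $S^2$ are conjugate to orthogonal ones, so each $\Sigma_i$ has an invariant round metric of area $1$. Let $\eta_0$ be the sum of the two area forms.

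The forms $\eta$ and $\eta_0$ are cohomologous. Moreover $\eta\wedge\eta_0>0$, since $\eta$ is positive on the fibers of both projections. Hence $(1-s)\eta+s\eta_0$ is symplectic for all $s\in[0,1]$. By averaging, choose a primitive of $\eta_0-\eta$ which is $\Gamma$-invariant and $\tau$-anti-invariant. The corresponding Moser isotopy commutes with $\Gamma\times\langle\tau\rangle$. So we may assume that $\eta=\eta_0$.

\smallskip
\emph{Step 2: the reversal.} On each factor, $\tau$ is a reflection or the antipodal map. Suppose that it fixes a point $z$ of one factor, say $\Sigma_2$. The circle bundle $\pi^{-1}(\Sigma_1\times\{z\})$ has Euler number $\pm1$, so it is a $3$-sphere. On it $\rho$ and $\varphi_{1/2}$ generate a free action of $\Z_2\times\Z_2$, which is impossible. Hence $\tau$ is antipodal on both factors.

\smallskip
\emph{Step 3: the total space.} The curvature of the round fibration \eqref{round fibration} is invariant under $\SO(3)\times\SO(3)$ and represents $c_1/2$. So it is also a sum of two round area forms of area $1$. We can thus identify the two bases, together with their curvature forms and involutions, in such a way that $\Gamma$ acts through $\SO(3)\times\SO(3)$. Over a simply connected base, a circle bundle with connection is determined by its curvature. Hence the identification lifts to a bundle isomorphism $F\colon Y\to Y_0$ with $F^*\alpha_0=\alpha$.

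A diffeomorphism of $Y_0$ which preserves $\alpha_0$ and covers the identity equals $\varphi_s$ for a constant $s$. So $F\rho F^{-1}=\varphi_s\rho_0$ for some $s$. Replacing $F$ by $\varphi_{-s/2}F$, we get $F\rho F^{-1}=\rho_0$. Similarly, for $g\in\Gamma$ we have $FgF^{-1}=\varphi_sA$ with $A\in\SO(4)$ and $s\in\R$. This map commutes with $\rho_0$, so $2s\in\Z$. As $\varphi_{1/2}=-\mathrm{Id}$, the map $\iota(g)=FgF^{-1}$ belongs to $\SO(4)$.
\end{proof}

\subsection{Comparing the two representations}
For a character $\lambda\colon\Gamma\to\U(1)$, let $S(\lambda)$ be the unit circle with $\Gamma$ acting through $\lambda$. The proof of the next lemma follows de Rham's proof that diffeomorphic spherical orbifolds are isometric \cite{dR}; see also \cite[Section 12]{Mil}.

\begin{Lemma}\label{torsion}
Let $\iota,\iota'\colon\Gamma\to\SO(4)$ be injective homomorphisms of a finite group. If the induced actions on $Y_0$ are equivariantly diffeomorphic, then $\iota$ and $\iota'$ are conjugate in $\O(4)$.
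\end{Lemma}

\begin{proof}
It is enough to compare traces, so we may assume that $\Gamma$ is cyclic of order $n\geq 2$. Write $\iota=\lambda_1\oplus\lambda_2$ on $\R^4=\C^2$. We must recover $\lambda_1$ and $\lambda_2$ from the action on $Y_0$, up to order and up to complex conjugation of each.

An element fixes $(x,v)\in Y_0$ exactly when it fixes the plane spanned by $x$ and $v$ pointwise. So the points with non-trivial stabilizer form two copies of $S(\lambda_i)$ for each $\lambda_i$ which is not injective. These characters are recovered from the rotation numbers of a generator. In particular we know how many of the $\lambda_i$ are injective.

To find the injective ones we use Reidemeister torsion. Let $\psi$ be a non-trivial character of $\Gamma$, and let $Z$ be a finite $\Gamma$-CW complex such that $\Gamma$ acts trivially on $H_*(Z;\Q)$. The complex $C_*(Z)\otimes_{\Z\Gamma}\C_\psi$ is acyclic. It has a basis, well defined up to roots of unity, indexed by the orbits of cells whose stabilizers lie in $\ker\psi$. Let $T_\psi(Z)$ be the absolute value of its torsion. It is multiplicative in exact sequences and invariant under subdivision \cite{Mil}. By \cite{Ill}, it is therefore an invariant of equivariant diffeomorphism for closed $\Gamma$-manifolds. If $\lambda$ is injective and $g_\lambda$ is the element with $\lambda(g_\lambda)=e^{2\pi i/n}$, then
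$$T_\psi(S(\lambda))=|\psi(g_\lambda)-1|.$$

We claim that $T_\psi(Z\times S(\mu))=1$ for every character $\mu$, provided that $\chi(Z)=0$. The circle $S(\mu)$ has one orbit of vertices and one orbit of edges, both with stabilizer $H=\ker\mu$. Let $g\in\Gamma$ move each vertex to the next one. The complex of $Z\times S(\mu)$ is the mapping cone of the endomorphism $g-1$ of $K=C_*(Z)\otimes_{\Z H}\C_\psi$, where $g$ acts on both factors. Its torsion is the alternating product of the determinants of $g-1$ on $H_*(K)$. If $\psi$ is non-trivial on $H$, then $H_*(K)=0$. Otherwise $H_*(K)=H_*(Z;\C)$, and $g-1$ acts on it by one non-zero scalar. In both cases the claim follows.

Now $S^3$ is the join of $S(\lambda_1)$ and $S(\lambda_2)$. Removing these two circles leaves the product of $S(\lambda_1)\times S(\lambda_2)$ with an open interval. Moreover, the map $(x,v)\mapsto(x,x^{-1}v)$ identifies $Y_0$ with $S^3\times S^2$, where $\Gamma$ acts on $S^2$ by rotations through a character $\mu$. Removing the two copies of $S^3$ over the poles leaves the product of $S^3\times S(\mu)$ with an open interval. By the claim,
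$$T_\psi(Y_0)=T_\psi(S^3)^2=T_\psi(S(\lambda_1))^2\,T_\psi(S(\lambda_2))^2.$$
So for every $\psi\neq 1$, the action on $Y_0$ determines the product of the numbers $|\psi(g_{\lambda_i})-1|$ over the injective $\lambda_i$. By Franz's independence lemma \cite[Section 12]{Mil}, two lists of generators of $\Gamma$ with the same length and the same such products agree up to order and inversion. This determines the injective $\lambda_i$ up to conjugation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main orbifolds}]
Let $\iota$ and $F$ be as in Proposition \ref{linearization}, and put $G=\iota(\Gamma)$. Then $F$ induces a diffeomorphism $T^1\mathcal O\to T^1(S^3/G)$ which preserves the Liouville forms and the reversals. It conjugates the geodesic flows, since these are the Reeb flows.

By Theorem \ref{thm geometrization}, the action of $\Gamma$ on $M$ is conjugate to the action on $S^3$ given by some $\iota'\colon\Gamma\to\SO(4)$. Differentiating the conjugacy and normalizing vectors, we see that $Y$ is also $\iota'$-equivariantly diffeomorphic to $Y_0$. By Lemma \ref{torsion}, $\iota$ and $\iota'$ are conjugate. Hence $\mathcal O$ is diffeomorphic to $S^3/G$.

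Finally, let $\mathcal O'$ be a second orientable Besse $3$-orbifold, with group $G'$. If $\mathcal O$ and $\mathcal O'$ are diffeomorphic, or if their geodesic fibrations are equivalent, then the orbifolds $Y_0/G$ and $Y_0/G'$ are diffeomorphic. Such a diffeomorphism lifts to the universal cover $Y_0$, equivariantly with respect to an isomorphism $G\to G'$. By Lemma \ref{torsion}, $G$ and $G'$ are conjugate in $\O(4)$. So the orbifolds are diffeomorphic and the fibrations are equivalent.
\end{proof}

\subsection{Lengths and volume}
We conclude by making the invariants explicit, with the notation of Subsection \ref{subsec spherical}.

\begin{Corollary}\label{lengths}
Let $\mathcal O$ be a Besse orbifold diffeomorphic to $S^3/G$, with $G<\SO(4)$. Normalize the metric so that the prime geodesics of the universal cover have length $2\pi$. Then $\mathcal O$ has volume $2\pi^2/|G|$. Its space of oriented geodesics is $(S^2\times S^2)/G$, and the least period of the geodesic represented by $(a,b)$ is the positive generator of the group
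$$\big\{\theta-\theta'\ :\ (e^{\theta a},e^{\theta'b})\in\Phi^{-1}(G)\big\}\subset\R.$$
\end{Corollary}

\begin{proof}
The volume of $\mathcal O$ is a universal multiple of $\int_{T^1\mathcal O}\alpha\wedge d\alpha\wedge d\alpha$. By Theorem \ref{main orbifolds} it thus suffices to treat the round metric. The isometry $\Phi_{p,q}$ fixes $(a,b)$ exactly when $p=e^{\theta a}$ and $q=e^{\theta'b}$ for some $\theta,\theta'$. It then acts on that geodesic by $x\mapsto e^{\theta a}xe^{-\theta'b}=e^{(\theta-\theta')a}x$.
\end{proof}

\begin{example}
For the Poincar\'e homology sphere we have $\Phi^{-1}(G)=\{\pm1\}\times I^*$, where $I^*$ is the binary icosahedral group. Its maximal cyclic subgroups have orders $4$, $6$ and $10$. So for every Besse metric on this manifold, normalized as above, the lengths of the prime geodesics are exactly $\pi$, $\pi/2$, $\pi/3$ and $\pi/5$, and the volume is $\pi^2/60$.
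\end{example}

\begin{Remark}
The Seifert fibrations of $S^3/G$ listed in \cite[Table 2]{MS} reappear inside the geodesic fibration. If $G$ preserves the Hopf fibration, then $x\mapsto(x,\pm ix)$ is a $G$-equivariant embedding of $S^3$ in $Y_0/\rho_0$ which maps Hopf fibers to fibers. By Theorem \ref{main orbifolds}, for every Besse metric on $\mathcal O\cong S^3/G$, the projectivized tangent bundle contains a copy of $\mathcal O$ on which the unoriented geodesics form the corresponding fibration of that table.
\end{Remark}

\end{document}
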